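\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{problem}{Problem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\T}{\mathcal T}
\newcommand{\W}{\mathcal W}
\newcommand{\n}{\mathbf n}
\newcommand{\E}{\mathbb E}
\newcommand{\cost}{\operatorname{cost}}

\begin{document}
\title[Homeomorphisms between Brownian Trees]{The Optimal H\"older Exponent of Homeomorphisms between Brownian Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two independent Brownian continuum random trees are almost surely homeomorphic. Budzinski and S\'enizergues raised the question of how regular a homeomorphism between them can be, and placed the best H\"older exponent between $0.101$ and $1-10^{-338}$. We prove that there is a sharp deterministic threshold, express it through finite Galton--Watson trees, and show that it lies between $0.58$ and $0.6$. For orientation-preserving homeomorphisms we obtain the complete answer: a $\gamma$-H\"older one exists if and only if $\gamma<1/2$. The homeomorphisms are built as inverse limits of nested partitions, after the construction of limits of tree-semilattices by Charbit, Hosseini and Ossona de Mendez.
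\end{abstract}
\maketitle

\section{Introduction}
The \emph{Brownian tree} of Aldous \cite{Ald93} is the scaling limit of large uniform binary trees. It is obtained from a normalized Brownian excursion $\mathbf e$ as the quotient $\T$ of $[0,1]$ by the pseudometric
$$d(s,t)=\mathbf e(s)+\mathbf e(t)-2\min_{[s,t]}\mathbf e .$$
Its topology is not random: two independent copies $\T$ and $\T'$ are almost surely homeomorphic \cite{CH,BT}. They also have the same dimension. One may therefore look for a homeomorphism $\Psi:\T\to\T'$ that is \emph{$\gamma$-H\"older}, meaning that
$$d(\Psi(x),\Psi(y))\le C\,d(x,y)^\gamma$$
for some finite $C$, with $\gamma$ as large as possible.

This question comes from the comparison of phylogenetic trees. Budzinski and S\'enizergues \cite{BS} observed that the common subtrees of two random trees constructed by Aldous \cite{Ald22} and Khezeli \cite{Khe} correspond to H\"older homeomorphisms. They also proved that exponents close to $1$ are impossible. Let $\gamma_-$ be the supremum of the $\gamma$ for which a $\gamma$-H\"older homeomorphism almost surely exists, and let $\gamma_+$ be the infimum of those for which there is almost surely none. The bounds of \cite{BS}, which to our knowledge have not been improved, are
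$$0.101\approx 5-2\sqrt6\ \le\ \gamma_-\ \le\ \gamma_+\ \le\ 1-10^{-338}.$$
That work leaves the following problem open.

\begin{problem}
Is $\gamma_-=\gamma_+$? What is the optimal H\"older exponent of a homeomorphism between two independent Brownian trees?
\end{problem}

Our approach starts from the theory of structural limits. To construct limits of tree-semilattices, Charbit, Hosseini and Ossona de Mendez \cite{CHO} cut a tree into $O(1/\epsilon)$ small parts, each attached to the rest in at most two places. They refine these partitions as $\epsilon\to0$ and take an inverse limit. We run this construction in two trees at once. As a part has only two ends, one refinement step amounts to placing a list of finite trees along an arc. The regularity of the limit is then governed by the length of arc that such a list requires.

Several other ideas are borrowed. Matched subdivisions are used to produce homeomorphisms of trees in \cite{CH,BT,BS}. Our computations rest on leaf erasure \cite{Nev,NP}. The plane formula in Lemma~\ref{lem:cost} is a metric counterpart of a theorem of Dairyko, Pudwell, Tyner and Wynn \cite{DPTW}, by which the number of plane binary trees of a given size avoiding a pattern depends only on the number of leaves of the pattern. An exponent is extracted from a recursion on a critical Galton--Watson tree in \cite{ABBDS}, for a different problem.

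\section{Statement of the Results}
\label{sec:res}
By a \emph{tree} we mean a rooted compact real tree $X$, not reduced to a point, in which the root has degree $1$ and all points have degree at most $3$. The other points of degree $1$ are the \emph{leaves}, and those of degree $3$ are the \emph{branch points}. An arc is \emph{ascending} if it leads away from the root. Each branch point interior to an ascending arc carries a \emph{side tree}, rooted at that point.

All our trees are \emph{plane}: the two subtrees above a branch point are marked left and right. For $\T$ the marks are read from the excursion. A homeomorphism is \emph{orientation-preserving} if it preserves the cyclic order (down, left, right) of the three directions at every branch point. A tree is \emph{rich} if every non-trivial ascending arc has side trees on both sides. Homeomorphisms are not required to preserve roots or orientations unless this is stated.

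A \emph{shape} is a finite rooted binary tree, with no distinction between left and right. We write $\sigma\preceq\tau$ if $\sigma$ is the shape induced by some set of leaves of $\tau$. Let $G$ be the shape of the critical binary Galton--Watson tree, in which a vertex has $0$ or $2$ children with probability $1/2$ each. Define
$$c(\tau)=\frac1{\Pr(\tau\preceq G)},\qquad q(x)=\Pr\bigl(c(G)>x\bigr),\qquad
\gamma_*=\liminf_{x\to\infty}\frac{-\log q(x)}{\log x}.$$

For arbitrary homeomorphisms we prove the following:
\begin{itemize}
\item almost surely there is a $\gamma$-H\"older homeomorphism from $\T$ to $\T'$ if $\gamma<\gamma_*$, and there is none if $\gamma>\gamma_*$, so that $\gamma_-=\gamma_+=\gamma_*$ (Theorem~\ref{thm:main});
\item the number $\gamma_*$ lies between the roots of two explicit equations, and in particular $0.58<\gamma_*<0.6$ (Theorem~\ref{thm:bounds}).
\end{itemize}
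We do not obtain a closed form for $\gamma_*$, and we do not decide the case $\gamma=\gamma_*$. For orientation-preserving homeomorphisms the answer is explicit:
\begin{itemize}
\item if $X$ is any rich tree of finite upper box dimension $D$, the optimal exponent of a homeomorphism from $\T$ to $X$ preserving root and orientation is $1/D$ (Theorem~\ref{thm:dim});
\item almost surely, an orientation-preserving $\gamma$-H\"older homeomorphism from $\T$ to $\T'$ exists if and only if $\gamma<1/2$ (Theorem~\ref{thm:plane}).
\end{itemize}

\section{Preliminaries}
A \emph{skeleton} of a tree $X$ is the union of the arcs from the root to finitely many leaves. Its \emph{vertices} are the root, these leaves, and its own branch points. They cut it into \emph{edges}, and a skeleton with $N$ leaves has $2N-1$ edges. The \emph{part} $X_e$ of an edge $e$ is the union of $e$ and its side trees. The parts cover $X$, and two of them can meet only in a common vertex.

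Let $\n$ be the measure on trees obtained from twice It\^o's measure of positive Brownian excursions. Each such tree carries a \emph{mass measure} $m$, the image of Lebesgue measure. We use the following standard facts.
\begin{itemize}
\item[(B1)] We have $\n(\text{height}>h)=1/h$. Multiplying distances by $t$ and masses by $t^2$ turns $\n$ into $t\n$. The measure $\n$ is a mixture of laws of rescaled copies of $\T$. Hence a scale-invariant property holds almost surely for $\T$ if and only if it holds $\n$-almost everywhere \cite[Ch.~XII]{RY}.
\item[(B2)] (Bismut's decomposition \cite[Ch.~XII]{RY}.) A \emph{strip} of length $h$ is a segment $[0,h]$ to which trees are attached, on the left and on the right, by two independent Poisson processes of intensity ${\rm d}t\otimes\n$. Under $\n({\rm d}T)\,m({\rm d}x)$, the height of $x$ has distribution $2\,{\rm d}h$. Given this height $h$, the tree $T$ seen along the arc from the root to $x$ is a strip of length $h$.
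\item[(B3)] (Neveu and Pitman \cite{NP}.) Let $T^h$ be the set of points of $T$ having a descendant at distance $h$. Under $\n(\,\cdot\mid\text{height}>h)$, the tree $T^h$ is a critical binary Galton--Watson plane tree whose edges, the root edge included, have independent exponential lengths of mean $h/2$.
\item[(B4)] The skeleton of $\T$ spanned by $N$ independent $m$-distributed leaves is uniform among plane binary trees with $N$ labelled leaves. The masses of its parts have the Dirichlet$(\frac12,\dots,\frac12)$ distribution \cite{Ald93,Ald94,Pit}.
\item[(B5)] Brownian excursions are H\"older of every order below $1/2$. Thus $\n$-almost every tree has upper box dimension at most $2$. For every $\delta>0$ it has a constant $C$ such that every part, and every subtree above a point, of mass $a$ has diameter at most $Ca^{1/2-\delta}$.
\end{itemize}
By (B2), the Brownian tree is almost surely rich.

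We write $\sigma*\tau$ for the shape whose root has subtrees $\sigma$ and $\tau$. An \emph{up-set} is a non-empty set of shapes closed upwards for $\preceq$. Let $U$ be an up-set not containing the one-leaf shape, and let $G_1,G_2$ be independent copies of $G$. Then $u=\Pr(G\in U)$ equals $\frac12\Pr(G_1*G_2\in U)$. As $G_1$ or $G_2$ lies in $U$ with probability $2u-u^2$, we get
\begin{equation}\label{eq:flux}
\Pr(G\in U)^2=\Pr(G_1\notin U,\ G_2\notin U,\ G_1*G_2\in U).
\end{equation}

\section{Embedding Finite Trees}
\subsection{The Cost of a Pattern}
\begin{definition}
A \emph{pattern} $P$ is a finite plane binary tree with a root edge added below it, together with a number $r_e\ge0$ for each edge $e$, positive for leaf edges. A tree $T$ \emph{contains} $P$ if $P$ embeds topologically in $T$, with its lowest point at the root, so that every edge $e$ becomes an arc of length greater than $r_e$. The \emph{cost} of $P$ is
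$$\cost(P)=1/\n(T\text{ contains }P).$$
In the \emph{plane case} the embedding has to respect left and right. In the \emph{free case} it does not.
\end{definition}

We call $r_e$ the length of $e$. By (B1), a single edge of length $r$ has cost $r$, and multiplying all lengths by $t$ multiplies the cost by $t$. By (B3), a pattern of shape $\tau$ with length $r$ on the leaf edges and $0$ elsewhere has free cost $r\,c(\tau)$. A pattern with at least two leaves consists of its root edge and two patterns, its \emph{halves}.

\begin{lemma}\label{lem:two}
Consider a finite family of patterns, each with at least two leaves and a root edge of length $0$. Let $\W$ be the set of trees containing one of them, and let $w=\n(\W)$.
\begin{enumerate}
\item The number $w^2$ is the $\n\otimes\n$-measure of the pairs $T_1,T_2\notin\W$ that contain the two halves of some member of the family (in the given order in the plane case, in either order in the free case).
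\item If all root edges are given length $r$, then $w$ becomes $w/(1+rw)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $h>0$ be smaller than all leaf lengths. A tree $T$ contains one of these patterns or halves if and only if $T^h$ contains it after its leaf lengths are reduced by $h$. So we may work with the Galton--Watson tree of (B3), where probabilities are $h$ times $\n$-measures. Decomposing at the end of the first edge proves (1), exactly as for \eqref{eq:flux}.

The number $Z$ of points at height $r$ in this tree is a birth and death process with both rates $1/h$. Hence $\E[1-(1-u)^Z]=u/(1+ur/h)$. The subtrees above these points are independent copies of the whole tree. Taking $u=hw$ proves (2).
\end{proof}

Define two symmetric functions by setting, for $s\ge t>0$,
$$\phi_-(s,t)=\frac{s+t+\sqrt{s^2+t^2}}2,\qquad \phi_+(s,t)=\frac{2s^2}{2s-t}.$$
They are homogeneous and non-decreasing in each variable. For all $s,t>0$ they satisfy $s+t/2\le\phi_-(s,t)\le\phi_+(s,t)\le s+t$.

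\begin{lemma}\label{lem:cost}
In the plane case, $\cost(P)=\sum_e r_e$. In the free case, if the root edge of $P$ has length $r$ and its halves have costs $s$ and $t$, then
$$r+\phi_-(s,t)\le\cost(P)\le r+\phi_+(s,t).$$
In particular, $\phi_-(c(\sigma),c(\tau))\le c(\sigma*\tau)\le\phi_+(c(\sigma),c(\tau))$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:two}(2) the root edge adds $r$ to the cost, so assume $r=0$. Let $s\ge t$ be the costs of the halves, and put $a=1/s$, $b=1/t$ and $w=1/\cost(P)$. A tree containing $P$ contains both halves, so $w\le a\le b$.

In the plane case Lemma~\ref{lem:two}(1) gives $w^2=(a-w)(b-w)$. This means $1/w=s+t$, and the formula follows by induction.

In the free case it gives
$$w^2=2(a-w)(b-w)-z^2,$$
where $z\in[0,a-w]$ is the measure of the trees that contain each half but not $P$. From $z\ge0$ we get $2(1/w-s)(1/w-t)\ge st$. As $1/w\ge s$, this means $1/w\ge\phi_-(s,t)$. From $z\le a-w$ we get $2bw\ge a(2b-a)$, which means $1/w\le\phi_+(s,t)$.
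\end{proof}

\subsection{The Exponent $\gamma_*$}
For $0<\kappa<1$ let $\nu_\kappa$ be the measure $\kappa s^{-\kappa-1}\,{\rm d}s$ on $(0,\infty)$, and put
$$J_\pm(\kappa)=\nu_\kappa\otimes\nu_\kappa\bigl\{(s,t)\in(0,1)^2:\ \phi_\pm(s,t)>1\bigr\}.$$
Both functions increase with $\kappa$, and $J_-\le J_+$.

\begin{theorem}\label{thm:bounds}
The equations $J_+(\gamma_1)=1$ and $J_-(\gamma_2)=1$ have unique solutions, and
$$0.58<\gamma_1\le\gamma_*\le\gamma_2<0.6.$$
\end{theorem}
\begin{proof}
Suppose that two measures on an interval satisfy $\mu(I)\le\mu'(I)$ for every final segment $I$. By two applications of Fubini's theorem, $\mu\otimes\mu\le\mu'\otimes\mu'$ on every set closed upwards in both coordinates. We combine this remark with \eqref{eq:flux} and Lemma~\ref{lem:cost}, noting that $c$ is non-decreasing for $\preceq$.

Assume $J_+(\kappa)<1$. We claim that $\Pr(c(G)\ge x)<2x^{-\kappa}$ for all $x>0$. Otherwise let $x$ be the infimum of the exceptions. Then $x>1$, and $\Pr(c(G)\ge x)\ge2x^{-\kappa}$ by monotonicity. Hence $\Pr(s\le c(G)<x)\le2\nu_\kappa([s,x))$ for all $s<x$. It follows that
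$$\Pr(c(G)\ge x)^2\le4\,\nu_\kappa\otimes\nu_\kappa\{s,t<x:\ \phi_+(s,t)\ge x\}=4x^{-2\kappa}J_+(\kappa),$$
a contradiction. So $\gamma_*\ge\kappa$.

Assume $J_-(\kappa)>1$. Choose $x_0$ such that the set defining $J_-(\kappa)$ still has measure greater than $1$ inside $(1/x_0,1)^2$. As $c$ is unbounded, $q$ is positive, so there is $b>0$ with $q(x)>bx^{-\kappa}$ on $[1,x_0]$. We claim that this inequality holds for all $x\ge1$. Otherwise let $x\ge x_0$ be the infimum of the exceptions. By right-continuity $q(x)\le bx^{-\kappa}$, so $\Pr(s<c(G)\le x)\ge b\,\nu_\kappa((s,x])$ for $1\le s<x$. It follows that
$$q(x)^2\ge b^2\,\nu_\kappa\otimes\nu_\kappa\{1<s,t\le x:\ \phi_-(s,t)>x\}>b^2x^{-2\kappa},$$
a contradiction. So $\gamma_*\le\kappa$.

It remains to evaluate $J_\pm$. For $t\le s<1$, the condition $\phi_+>1$ reads $t>2s(1-s)$, and the condition $\phi_->1$ reads $st>2(1-s)(1-t)$. Integrate over $t$ and substitute $s=1/(1+y)$. With $y_0=1/\sqrt2$ and $v(y)=(1+y)^{\kappa-1}(1+2y)^\kappa$, we find
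\begin{align*}
J_+(\kappa)-1&=2^{-\kappa}\Bigl(2\kappa\int_0^1y^{-\kappa}(1+y)^{3\kappa-1}\,{\rm d}y-8^\kappa\Bigr),\\
J_-(\kappa)-1&=2^{1-\kappa}\kappa\int_0^{y_0}y^{-\kappa}v(y)\,{\rm d}y-(1+y_0)^{2\kappa}.
\end{align*}
In particular, both functions are continuous.

Let $\kappa=0.58$. Taylor's formula gives
$$(1+y)^{0.74}\le1+0.74y-0.0962y^2+0.0405y^3,$$
so the first integral is less than $2.875$. As $1.16\cdot2.875=3.335$ and $8^{0.58}>3.34$, we have $J_+(0.58)<1$.

Let $\kappa=0.6$. With $A=1/(1+y)$ and $B=2/(1+2y)>A$, we have
$$v''/v=(1-\kappa)\bigl((2-\kappa)A^2-2\kappa AB-\kappa B^2\bigr)<0.$$
So $v$ lies above its chord on $[0,y_0]$, where $v(0)=1$ and $v(y_0)>1.37$. The first term of $J_-(0.6)-1$ is therefore at least
$$0.6\cdot2^{0.2}\Bigl(\frac1{0.4}+\frac{0.37}{1.4}\Bigr)>1.905,$$
while $(1+y_0)^{1.2}<1.9$. Thus $J_-(0.6)>1$. As $J_-\le J_+$, both roots lie in $(0.58,0.6)$.
\end{proof}

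\subsection{Spacing}
The quantity $c(\tau)$ allows branch points to be arbitrarily close to each other, whereas we shall need room on every edge. Let $\bar c(\tau)$ be the free cost of $\tau$ with length $1$ on all edges. The next lemma shows that this extra requirement does not affect exponents.

\begin{lemma}\label{lem:space}
For every shape $\tau$ and every $\epsilon\in(0,1]$, we have $\bar c(\tau)\le(10/\epsilon)\,c(\tau)^{1+\epsilon}$.
\end{lemma}
\begin{proof}
Put $\theta=\epsilon/10$. Let $D(T)$ be the set of shapes that $T$ contains with length $1$ on the leaf edges and $\theta$ on the others. This set is closed downwards, and $\n(D(T)\neq\emptyset)=1$. For an up-set $U$, write
$$\pi(U)=\Pr(G\in U),\qquad\lambda(U)=\n(D(T)\cap U\ne\emptyset).$$
Fix $N$, and let $\mathcal U$ be the finite family of up-sets whose minimal elements have at most $N$ leaves. We prove that $\lambda(U)\ge\pi(U)^{1+\epsilon}$ for all $U\in\mathcal U$. For the up-set generated by $\tau$, this gives $\theta\,\bar c(\tau)\le c(\tau)^{1+\epsilon}$, as required.

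Let $U$ be a counterexample, maximal for inclusion. It does not contain the one-leaf shape. Put $u=\pi(U)$, $\beta=u^{1+\epsilon}$ and $K=(1+\epsilon)u^\epsilon\le2$. Define $\W$ and $w$ as in Lemma~\ref{lem:two} from the minimal elements of $U$, with the lengths above but with root length $0$. Then $w/(1+\theta w)=\lambda(U)<\beta$, so
\begin{equation}\label{eq:w}
w\le\beta+2\theta\beta^2.
\end{equation}
For every $U'\in\mathcal U$ containing $U$ we have
\begin{equation}\label{eq:dom}
\n\bigl(T\notin\W,\ D(T)\cap U'\ne\emptyset\bigr)\ge K\,\Pr(G\in U'\setminus U)-2\theta\beta^2.
\end{equation}
This is trivial if $U'=U$. Otherwise the left side is at least $\pi(U')^{1+\epsilon}-w$ by maximality, and \eqref{eq:dom} follows from \eqref{eq:w} and the convexity of $x^{1+\epsilon}$.

For a shape $\sigma$, let $U_\sigma=\{\sigma':\sigma*\sigma'\in U\}$. A minimal element of $U$ below $\sigma*\sigma'$ is below $\sigma$, or below $\sigma'$, or has one half below each. Hence $U_\sigma$ belongs to $\mathcal U$ and contains $U$, and the same holds for unions of such sets. For the same reason, Lemma~\ref{lem:two}(1) can be written
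$$w^2=\n\otimes\n\bigl\{T_1,T_2\notin\W:\ \sigma*\sigma'\in U\text{ for some }\sigma\in D(T_1),\ \sigma'\in D(T_2)\bigr\}.$$
For fixed $T_1\notin\W$ with $D(T_1)\ne\emptyset$, apply \eqref{eq:dom} to $T_2$ with $U'=\bigcup_{\sigma\in D(T_1)}U_\sigma$. Integrating over $T_1$ gives
$$w^2\ge K\sum_{\sigma'\notin U}\Pr(G=\sigma')\,\n\bigl(T_1\notin\W,\ D(T_1)\cap U_{\sigma'}\ne\emptyset\bigr)-2\theta\beta^2.$$
Now apply \eqref{eq:dom} to $T_1$, and then \eqref{eq:flux}. We obtain
$$w^2\ge K(Ku^2-2\theta\beta^2)-2\theta\beta^2\ge\bigl((1+\epsilon)^2-6\theta\bigr)\beta^2>(1+2\theta)^2\beta^2,$$
which contradicts \eqref{eq:w}.
\end{proof}

\begin{lemma}\label{lem:tail}
Let $0<\kappa<\gamma_*$, $\alpha=1/(2\kappa)$ and $\delta,b>0$. If $\tau$ is the shape of a uniform plane binary tree with $j\le M$ leaves, then
$$\Pr\bigl(\bar c(\tau)>M^{\alpha+\delta}\bigr)\le C M^{-b},$$
where $C$ depends only on $\kappa$, $\delta$ and $b$.
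\end{lemma}
\begin{proof}
By Lemma~\ref{lem:space} it suffices to prove this for $c$ in place of $\bar c$. Put $\epsilon=1/(2\sqrt M)$ and $A=\epsilon^{-1/\kappa}$. Let $G_\epsilon$ be the binary Galton--Watson tree with branching probability $(1-\epsilon)/2$, and let $Z=c(G_\epsilon)$. By Lemma~\ref{lem:cost}, if the root branches then $Z\le Z_1+Z_2$, where $Z_1,Z_2$ are independent copies of $Z$. In particular $Z$ is at most the number of leaves, so all its moments are finite.

We can couple $G_\epsilon\preceq G$. Thus $\Pr(Z>x)\le Cx^{-\kappa}$, which gives $\Pr(Z>A/2)\le C\epsilon$ and $\E\min(Z,A)\le C\epsilon A$. Moreover,
$$(Z_1+Z_2-A)_+\le(Z_1-A)_++(Z_2-A)_++\min(Z_1,Z_2,A)\,\mathbf 1_{\max(Z_1,Z_2)>A/2}.$$
Taking expectations, we get $\E(Z-A)_+\le(1-\epsilon)\E(Z-A)_++C\epsilon^2A$. Hence $\E Z\le C\epsilon A$. For an integer $p\ge2$ we have in the same way
$$\epsilon\,\E Z^p\le1+\sum_{i=1}^{p-1}\binom pi\,\E Z^i\,\E Z^{p-i}.$$
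As $\epsilon A\ge1$, induction yields $\E Z^p\le C_p\,\epsilon A^p$.

The tree $G_\epsilon$ has exactly $j$ leaves with probability at least a constant times $j^{-3/2}(1-\epsilon^2)^j$, hence at least a constant times $M^{-3/2}$. It is then uniform. By Markov's inequality, $\Pr(c(\tau)>M^{\alpha+\delta})\le C'_pM^{3/2-p\delta}$, and $p$ is arbitrary.
\end{proof}

\section{Limits of Embeddings}
In this section $X$ is a fixed rich tree, and we construct a homeomorphism onto $X$ from $\n$-almost every tree $T$. The plane and free cases are treated together.

\subsection{Partitions of Trees}
The parts of a skeleton play the role of the $\epsilon$-partitions of \cite{CHO}. As in that paper, asking that each part have only two ends changes the number of parts by no more than a constant factor.

\begin{lemma}\label{lem:part}
Let $L$ be a finite set of leaves such that every point of $X$ is within distance $\rho$ of $L$. Then the skeleton spanned by $L$ has fewer than $2|L|$ parts, each of diameter at most $4\rho$.
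\end{lemma}
\begin{proof}
An arc from a point of $X_e$ to a point of $L$ contains an end of $e$. So every point of $X_e$ is within $\rho$ of an end of $e$. Applied to the midpoint of $e$, this shows that the two ends are at distance at most $2\rho$.
\end{proof}

Let $S_1\subseteq S_2\subseteq\cdots$ be skeleta of $X$. Assign a number $r_k(e)>0$ to each edge $e$ of $S_k$, so that $S_k$ becomes a pattern. The edges of $S_{k+1}$ lying in $X_e$ form a path $e_0,\dots,e_j$ along $e$, with patterns $P_1,\dots,P_j$ attached at its inner vertices. Here $j=0$ is allowed. The \emph{price} of $e$ is
$$F_k(e)=\sum_{i=0}^jr_{k+1}(e_i)+\sum_{i=1}^j\cost(P_i).$$

\begin{definition}\label{def:scheme}
The sequence $(S_k,r_k)$ is a \emph{scheme} if the following conditions hold.
\begin{enumerate}
\item The largest diameter $\Delta_k$ of a part of $S_k$ tends to $0$, and so does $\cost(S_k)$.
\item There are $\eta>0$ and $\epsilon_k>0$ such that, for all large $k$, we have $\epsilon_k\le2^{-k}$, the skeleton $S_k$ has at most $1/\epsilon_k$ edges, and every edge satisfies
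$$r_k(e)\ge\epsilon_k,\qquad F_k(e)\le\epsilon_k^\eta\,r_k(e).$$
\item In the plane case, every edge of $S_k$ has patterns $P_i$ on both sides.
\end{enumerate}
\end{definition}

\subsection{Approximations}
An ascending arc of $T$ \emph{accepts} the edge $e$ of $S_k$ if it has $j$ interior branch points such that:
\begin{itemize}
\item they cut the arc into pieces longer than $r_{k+1}(e_0),\dots,r_{k+1}(e_j)$, in this order;
\item their side trees contain $P_1,\dots,P_j$, in this order, and in the plane case lie on the same sides as these patterns.
\end{itemize}
An arc accepts $e$ as soon as one of its subarcs does. The next lemma applies to all arcs at once, so it can be used on arcs chosen after looking at $T$.

\begin{lemma}\label{lem:accept}
Given a scheme, $\n$-almost every tree $T$ has the following properties.
\begin{enumerate}
\item It contains $S_k$ for infinitely many $k$.
\item For all large $k$ and every edge $e$ of $S_k$, every ascending arc of length at least $r_k(e)/4$ accepts $e$.
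\end{enumerate}
\end{lemma}
\begin{proof}
A strip of length $h$ has a side tree containing $S_k$ with probability at least $1-\exp(-h/\cost(S_k))$, which tends to $1$. So (1) holds almost surely for strips of any length, and we conclude by (B2).

For (2), put $\ell=r_k(e)/12$ and $F=F_k(e)$. Walk up a strip as follows: advance by $r_{k+1}(e_0)$, continue to the first side tree suitable for $P_1$, advance by $r_{k+1}(e_1)$, and so on. The length $Y$ needed is $\sum_ir_{k+1}(e_i)$ plus independent exponential variables of means at most $\cost(P_i)$. Both $\exp(x/2)$ and $(1-x/2)^{-1}$ are at most $2^x$ on $[0,1]$, so $\E\exp(Y/(2F))\le2$. Hence a strip of length $\ell$ fails to accept $e$ with probability at most
$$p_k=2\exp(-\epsilon_k^{-\eta}/24).$$

Fix $H$. Call a point of $T$ \emph{$k$-bad} if it has height at most $H$ and, for some edge $e$ of $S_k$ and some integer $i$, its ancestral line has a segment between heights $i\ell$ and $(i+1)\ell$ that does not accept $e$. By (B2), the integral under $\n$ of the mass of $k$-bad points is at most $24H^2\epsilon_k^{-2}p_k$. By Markov's inequality and the Borel--Cantelli lemma, this mass is less than $\epsilon_k^4$ for all large $k$, for $\n$-almost every $T$.

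Suppose that $T$ has height at most $H$ and that an ascending arc of length at least $3\ell$ does not accept $e$. This arc includes a segment as above, followed by a further length $\ell\ge\epsilon_k/12$. All points above the segment are $k$-bad. By (B5) their mass is at least $\epsilon_k^3$ times a positive constant depending only on $T$. This is impossible for large $k$. Finally, let $H$ run through the integers.
\end{proof}

\subsection{The Limit Homeomorphism}
\begin{theorem}\label{thm:limit}
Given a scheme, for $\n$-almost every $T$ there is a homeomorphism $\Psi:T\to X$ such that, for all large $k$,
$$d(x,y)<\min_er_k(e)\quad\Longrightarrow\quad d(\Psi(x),\Psi(y))\le2\Delta_k.$$
It preserves the root, and in the plane case the orientation.
\end{theorem}
\begin{proof}
Let $T$ be rich and satisfy Lemma~\ref{lem:accept}. For $k\ge k_0$ we construct nested skeleta $R_k$ of $T$ and compatible isomorphisms of rooted trees $S_k\to R_k$, such that the image of every edge $e$ is longer than $r_k(e)$. In the plane case they respect left and right.

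Choose $k_0$ such that $T$ contains $S_{k_0}$, and such that Lemma~\ref{lem:accept}(2) and the inequality $F_k(e)\le r_k(e)/4$ hold for all $k\ge k_0$. Whenever we embed a pattern, we prolong its leaf edges to leaves of $T$. This gives $R_{k_0}$. The image of each edge of $S_k$ accepts that edge, so $R_k$ can always be extended to $R_{k+1}$.

\emph{Reaching all branch points.} Enumerate the branch points of $T$, and let $z$ be the first that is not yet a vertex. Let $b$ be the point of $R_k$ closest to $z$. It is a branch point, interior to the image $[x,y]$ of an edge $e$. Fix a non-trivial ascending arc $I$ that starts at $z$ and lies in the side tree at $b$. We extend $R_k$ arbitrarily on the other edges, and on $e$ we do one of two things.
\begin{itemize}
\item Suppose that $[x,b]$, $[b,y]$ and $I$ all have length at least $r_k(e)$. Suppose also that $e$ has a pattern $P_i$, which in the plane case must be on the same side as the side tree at $b$. All three arcs accept $e$. We place $P_1,\dots,P_{i-1}$ along $[x,b]$ and $P_{i+1},\dots,P_j$ along $[b,y]$. We place $P_i$ in a side tree of $I$ and prolong its root edge down to $b$. Then $b$ is a vertex of $R_{k+1}$, and $z\in R_{k+1}$.
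\item Otherwise we \emph{wait}. We take the longer of $[x,b]$ and $[b,y]$, and place all the $P_i$ along its half that is farther from $b$. This half has length at least $r_k(e)/4$, and lies at distance at least $r_k(e)/4$ from $b$. We keep $z$, $b$ and $I$ for the next step.
\end{itemize}

We cannot wait forever. Indeed, suppose that we wait from step $k_1$ on. Let $t_k$ be the value of $r_k$ on the edge whose image contains $b$, and let $d_k$ be the distance from $b$ to the nearer end of that image. Then $t_{k+1}\le t_k/4$ and $d_{k+1}\ge\min(d_k,t_k/4)$. Hence $t_k\to0$ and $d_k\ge\min(d_{k_1},t_k)$, so the three length conditions hold for all large $k$. In the plane case a suitable $P_i$ always exists. In the free case there is none only when the edge is not subdivided, and this cannot persist because $\Delta_k\to0$.

So $z$ eventually lies on the skeleton. From then on $b=z$, and $z$ eventually becomes a vertex. Thus every branch point of $T$ is a vertex of some $R_k$.

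\emph{The inverse limit.} The largest diameter of a part of $R_k$ tends to $0$. Otherwise, by K\H onig's lemma and compactness, some nested sequence of parts would have a non-trivial arc in its intersection. The interior of this arc contains a branch point, which is eventually a vertex. But a vertex is never interior to an arc lying in a single part.

Consider the sequences of edges $(e_k)$, with $e_k$ in $S_k$, whose parts are nested. Each of them determines one point of $X$ and, through the isomorphisms, one point of $T$. All points of both trees arise in this way. In either tree, two sequences determine the same point if and only if their $k$th edges share a vertex for every $k$. This defines a bijection $\Psi:T\to X$, which agrees with the isomorphisms on the vertices.

If two points of $T$ lie in disjoint parts of $R_k$, the arc between them contains a whole edge of $R_k$. So two points at distance less than $\min_er_k(e)$ lie in parts that meet, and their images are within $2\Delta_k$. In particular $\Psi$ is continuous, and by compactness it is a homeomorphism.
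\end{proof}

\section{Applications: Optimal Exponents}
The existence of a $\gamma$-H\"older homeomorphism is not affected by rescaling either tree. By (B1), we may therefore replace a Brownian tree by an $\n$-generic tree when convenient.

\begin{theorem}\label{thm:main}
Let $\T,\T'$ be independent Brownian trees. If $0<\gamma<\gamma_*$, then almost surely there is a $\gamma$-H\"older homeomorphism from $\T$ to $\T'$. If $\gamma>\gamma_*$, then almost surely there is none.
\end{theorem}
\begin{proof}
\emph{Existence.} Fix $1/2<\kappa<\gamma_*$ and $0<\delta<1/6$, and put $\alpha=1/(2\kappa)<1$. Let $N_k=\lceil\exp((1+\delta)^k)\rceil$, so that $N_{k+1}\sim N_k^{1+\delta}$. Let $S_k$ be the skeleton of $X=\T'$ spanned by the first $N_k$ terms of a sequence of independent $m$-distributed leaves. Give all its edges the length $r_k=N_k^{-\alpha-6\delta}$. We check that this is almost surely a scheme in the free case. Each estimate below holds for all large $k$, by the Borel--Cantelli lemma.

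By (B4), every part of $S_k$ has mass at most $N_k^{-1+\delta^2}$. By (B5) it follows that $\Delta_k\le N_k^{-1/2+\delta}$. By the binomial tail bound, every part receives at most $M_k-1$ new leaves in $S_{k+1}$, where $M_k=N_k^{\delta+2\delta^2}$.

The edges of $S_{k+1}$ in $X_e$ form a pattern $Q_e$, whose leaves are the new leaves in $X_e$ and the upper end of $e$. By (B4), it is uniform given its number of leaves. Lemma~\ref{lem:tail} thus gives
$$\cost(S_k)\le r_kN_k^{\alpha+\delta}\to0,\qquad\cost(Q_e)\le r_{k+1}M_k^{\alpha+\delta}\quad\text{for all }e.$$
Apply Lemma~\ref{lem:cost} and the inequality $\phi_-(s,t)\ge s+t/2$ at each vertex along $e$. This shows that $F_k(e)\le2\cost(Q_e)$. As $(1+2\delta)(\alpha+\delta)\le\alpha+4\delta$, we get
$$F_k(e)\le2r_{k+1}N_k^{\delta(\alpha+4\delta)}\le N_k^{-\delta^2}r_k.$$
So Definition~\ref{def:scheme} is satisfied with $\epsilon_k=N_k^{-2}$ and $\eta=\delta^2/2$.

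Let $\Psi$ be given by Theorem~\ref{thm:limit}. If $r_{k+1}\le d(x,y)<r_k$ and $k$ is large, then $d(\Psi(x),\Psi(y))\le2N_k^{-1/2+\delta}$. Hence $\Psi$ is H\"older with exponent
$$\frac{1/2-\delta}{(1+\delta)(\alpha+6\delta)}.$$
This tends to $\gamma_*$ as $\delta\to0$ and $\kappa\to\gamma_*$.

\emph{Non-existence.} Let $\gamma_*<\kappa<\kappa'<\gamma$. There are $x_j\to\infty$ with $q(x_j)\ge x_j^{-\kappa}$. Put $\rho_j=x_j^{-\kappa'}$. Call a tree $Y$ \emph{$j$-heavy} if its height exceeds $\rho_j$ and the shape $\tau$ of $Y^{\rho_j}$ satisfies $c(\tau)>x_j$. By (B3), the $j$-heavy trees have $\n$-measure $q(x_j)/\rho_j$, which tends to infinity. By (B2), $\n$-almost every tree $X$ has two disjoint $j$-heavy side trees for infinitely many $j$. Fix such an $X$, and such a pair for each of these $j$.

Let $\Psi:T\to X$ be a $\gamma$-H\"older homeomorphism with constant $C$. One of the two side trees misses the image of the root of $T$, so its preimage is a subtree above a branch point of $T$. This side tree contains its shape $\tau$ with leaf lengths $\rho_j$. Therefore $T$ contains $\tau$ with leaf lengths $(\rho_j/C)^{1/\gamma}$ and other lengths $0$. The trees $T$ containing one of the two possible patterns have $\n$-measure at most
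$$2\,(C/\rho_j)^{1/\gamma}x_j^{-1}=2\,C^{1/\gamma}x_j^{\kappa'/\gamma-1},$$
which tends to $0$. We conclude by letting $C$ run through the integers.
\end{proof}

In the plane case the cost does not depend on the shape, so only the number of parts matters and the target can be any rich tree. The second half of the next proof uses a relation between variation and box dimension of the kind studied by Picard \cite{Pic}.

\begin{theorem}\label{thm:dim}
Let $X$ be a rich tree of finite upper box dimension $D$. A $\gamma$-H\"older homeomorphism from $\T$ to $X$ preserving root and orientation almost surely exists if $0<\gamma<1/D$, and almost surely does not exist if $\gamma>1/D$.
\end{theorem}
\begin{proof}
\emph{Existence.} Fix $\delta>0$ and let $\rho_k=\exp(-(1+\delta)^k)$. The leaves of a rich tree are dense, so there is a $\rho_k$-dense set of $O(\rho_k^{-D-\delta/2})$ leaves. We obtain $S_k$ from $S_{k-1}$ by adding this set, and one leaf on each side of every edge of $S_{k-1}$. The latter operation multiplies the number of leaves by at most $5$, so $S_k$ has $O(\rho_k^{-D-\delta})$ edges. By Lemma~\ref{lem:part}, $\Delta_k\le4\rho_k$. Define
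$$r_k(e)=\rho_k^\delta\sum_{i\ge k}\rho_i^{D+2\delta}\,\bigl|\{\text{edges of $S_i$ lying in }X_e\}\bigr|.$$
By Lemma~\ref{lem:cost}, $\cost(S_k)=\sum_er_k(e)$ tends to $0$. By the same lemma, $F_k(e)$ is the sum of $r_{k+1}$ over the edges of $S_{k+1}$ in $X_e$, so
$$F_k(e)\le(\rho_{k+1}/\rho_k)^\delta\,r_k(e)=\rho_k^{\delta^2}r_k(e).$$
We thus have a scheme in the plane case, with $\epsilon_k=\rho_k^{D+3\delta}$. The homeomorphism of Theorem~\ref{thm:limit} is H\"older with exponent $1/((1+\delta)(D+3\delta))$, and $\delta$ is arbitrary.

\emph{Non-existence.} Let $p=1/\gamma<D$, and write $|e|$ for the length of an edge in $X$. We claim that $\sum_e|e|^p$ is unbounded over the skeleta of $X$. Suppose that it is bounded by $V$, and let $\rho$ be small. Choose a highest leaf above each tip of $X^\rho$, and let $S$ be the skeleton they span. Every point of $X$ is within $\rho$ of $S$. The leaf edges of $S$ have length at least $\rho$, so $S$ has at most $2V\rho^{-p}$ edges. By adding leaves, we can cut every edge of $S$ longer than $3\rho$ into pieces of lengths between $\rho$ and $3\rho$, and there are at most $V\rho^{-p}$ such pieces. Hence $X$ is covered by $3V\rho^{-p}$ balls of radius $4\rho$. This gives $D\le p$, a contradiction.

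Suppose that $T$ admits a homeomorphism as in the statement, with H\"older constant less than $C$. Then $T$ contains every skeleton of $X$ in the plane sense, with lengths $(|e|/C)^p$. By Lemma~\ref{lem:cost}, such trees $T$ have $\n$-measure at most $C^p/\sum_e|e|^p$, which is arbitrarily small.
\end{proof}

When the target is Brownian, the critical exponent can be excluded as well.

\begin{theorem}\label{thm:plane}
Let $\T,\T'$ be independent Brownian trees and let $\gamma>0$. Almost surely, there is an orientation-preserving $\gamma$-H\"older homeomorphism from $\T$ to $\T'$ if and only if $\gamma<1/2$.
\end{theorem}
\begin{proof}
Existence for $\gamma<1/2$ follows from (B5) and Theorem~\ref{thm:dim}. As the trees are bounded, it remains to exclude $\gamma=1/2$.

For a tree $X$, let $V(X)$ be the supremum over its skeleta of $\sum|e|^2$, the sum being taken over the leaf edges. We first show that $V=V(\T)$ is almost surely infinite. Consider the side trees along the arc from the root to an $m$-distributed leaf. Their masses $m_i$ add up to $1$. Given these masses, they are independent rescaled Brownian trees, by (B1) and (B2). Hence $V\ge\sum_im_iV_i$, where the $V_i$ are independent copies of $V$, independent of the masses. For $\psi(x)=1-\exp(-x)$, Jensen's inequality gives
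$$\E\,\psi(V)\ge\E\,\psi\Bigl(\sum_im_iV_i\Bigr)\ge\E\sum_im_i\,\psi(V_i)=\E\,\psi(V).$$
So equality holds throughout. By strict concavity the $V_i$ are almost surely all equal, and thus $V$ is a constant in $[0,\infty]$. As $V$ is at least the square of the height of $\T$, which is an unbounded random variable, this constant is $\infty$.

By (B2), $\n$-almost every $X$ therefore has two disjoint side trees on which $V$ is infinite. Fix such an $X$ and such a pair. Let $\Psi:T\to X$ be an orientation-preserving $\frac12$-H\"older homeomorphism with constant less than $C$. One of the two side trees misses the image of the root, and on it $\Psi^{-1}$ respects left and right. So $T$ contains every skeleton of this side tree in the plane sense, with length $(|e|/C)^2$ on each leaf edge $e$ and $0$ elsewhere. By Lemma~\ref{lem:cost} these patterns have unbounded cost. Hence, for each of the two side trees and each integer $C$, such trees $T$ form an $\n$-null set.
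\end{proof}

\end{document}
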